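# The Kudla–Rapoport formula for the spherical Hecke algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Kudla–Rapoport formula on unramified unitary Rapoport–Zink spaces to arbitrary Hecke translates of special cycles, in every dimension and codimension. This settles a conjecture of Howard on Hecke translates of $n$ special divisors. His formula holds if $n=2$ or if at most $n/2$ of the divisors are translated. For every $n\ge3$ it can fail with one more translate. It holds in general once the standard section in the Whittaker function is replaced by a Hecke translate of the spherical section.

## 1. Introduction

### 1.1 Setting

Let $p$ be an odd prime. Let $F_0/\mathbb Q_p$ be finite, with uniformizer $\varpi$ and residue field of size $q$. Let $F/F_0$ be the unramified quadratic extension, and let $\breve O$ be the ring of integers of its completed maximal unramified extension.

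Fix $n\ge2$. There are two hermitian spaces of dimension $n$. One, $V$, contains a self-dual lattice $\Xi$, with stabilizer $K\subset U(V)$. The other, $\mathbb V$, contains none and has Witt index $w=\lfloor (n-1)/2\rfloor$. Gram matrices of tuples are normalized so that $(xa,xa)=a^*(x,x)a$. A *vertex lattice of type $t$* is a lattice with $\varpi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ and $\Lambda^\vee/\Lambda$ of length $t$. We write $\mathbf 1_r$ for the characteristic function of $\Xi^r\subset V^r$.

**Special cycles.** Let $\mathcal N$ be the unitary Rapoport–Zink space of signature $(1,n-1)$, with universal object $X$ [KR1, LZ]. It is formally smooth over $\breve O$ of relative dimension $n-1$. Let $\bar E$ be the canonical lift of signature $(0,1)$. The space of special homomorphisms is $\mathbb V$, and each $0\ne y\in\mathbb V$ defines a Cartier divisor $\mathcal Z(y)$, the locus where $y$ lifts to a homomorphism $\bar E\to X$. For a linearly independent tuple $x=(x_1,\dots,x_r)$ put
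$$\mathcal Z(x)=\bigcap_i\mathcal Z(x_i),\qquad \mathbf Z(x)=\mathcal O_{\mathcal Z(x_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{\mathcal Z(x_r)}.$$
The first depends only on the lattice $L$ spanned by $x$ and is also written $\mathcal Z(L)$. It is empty unless $(x,x)$ is integral.

**Hecke operators.** For even $t$ with $2\le t\le n$, Li, Rapoport and Zhang [LRZ, §§4–5] use the diagram
$$\mathcal N\xleftarrow{\ \pi_1\ }\mathcal N^{[0,t]}\xrightarrow{\ \pi_2\ }\mathcal N^{[t]}.$$
Here $\mathcal N^{[t]}$ is the regular formal scheme classifying objects $Y$ whose polarization has kernel in $Y[\varpi]$ of order $q^{2t}$. The middle space classifies isogenies $Y\to X$ compatible with polarizations and framings. Both maps are proper, and they are finite étale on rigid generic fibres. The atomic Hecke operator is
$$\mathbb T^{(t)}=R\pi_{1*}\,L\pi_2^*\,R\pi_{2*}\,L\pi_1^*.$$

The corresponding atomic Hecke function $f^{(t)}(g)$ counts the vertex lattices of type $t$ in $\Xi\cap g\Xi$. These functions generate the commutative spherical Hecke algebra of $(U(V),K)$, and they are invariant under $g\mapsto g^{-1}$.

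By a *Hecke operator* $\mathbb T$ we mean a $\mathbb Q$-linear combination of words in the $\mathbb T^{(t)}$. Its *function* $f$ is the same expression in the $f^{(t)}$. We do not assume the conjecture of [LRZ] that the $\mathbb T^{(t)}$ commute.

**Whittaker functions.** Let $G_r=U(r,r)$, with Siegel parabolic $P_r=\{n(b)m(a)\}$ and standard hyperspecial subgroup $K_r$. Fix an unramified additive character $\psi$ of $F_0$ and put $\mu(a)=(-1)^{n\,\mathrm{val}(\det a)}$. The Weil representations of $G_r$ on $S(V^r)$ and $S(\mathbb V^r)$ satisfy
$$(n(b)m(a)\varphi)(v)=\mu(a)\,|\det a|_F^{n/2}\,\psi(\mathrm{tr}\,b(v,v))\,\varphi(va).\tag{1}$$

Let $I(s)$ be the space of smooth functions on $G_n$ that transform on the left under $P_n$ by $\mu(a)|\det a|_F^{s+n/2}$. A section is *standard* if its restriction to $K_n$ is independent of $s$. A *holomorphic section* is a finite combination of standard sections with holomorphic coefficients. For $\varphi\in S(V^n)$, let $\Phi_\varphi$ be the standard section whose value at $s=0$ is $g\mapsto(g\varphi)(0)$. The spherical section is $\Phi^\circ=\Phi_{\mathbf 1_n}$.

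For nonsingular $T$ and a holomorphic section $\Phi$, the function
$$W_T(s,\Phi)=\int_{\mathrm{Herm}_n(F)}\Phi_s\!\left(\begin{pmatrix}0&1\\-1&0\end{pmatrix}n(b)\right)\psi(-\mathrm{tr}\,Tb)\,db$$
is entire. Put
$$\partial W_T(\Phi)=\frac{W_T'(0,\Phi)}{c(n)\log q^2},\qquad c(n)=\prod_{i=1}^n\bigl(1-(-q)^{-i}\bigr).$$

### 1.2 Previous results

Let $x$ be a basis of $\mathbb V$ and $T=(x,x)$. The Kudla–Rapoport formula is
$$\chi(\mathcal N,\mathbf Z(x))=\partial W_T(\Phi^\circ).\tag{KR}$$
The right side is the normalized derivative $\alpha'(1_n,T)/\alpha(1_n,1_n)$ of a representation density. Kudla and Rapoport [KR1] proved (KR) for zero-dimensional intersections. Terstiege [T] proved it for $n=3$ and $F_0=\mathbb Q_p$. Li and Zhang [LZ] proved it in general. Analogues for ramified extensions and parahoric levels are in [LL, HLSY, CHZ, Luo].

Howard [H2] conjectured an extension to the whole Hecke algebra: for Hecke operators $\mathbb T_i$ with functions $f_i$,
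$$\chi\Bigl(\mathcal N,\ \bigotimes_{i=1}^n{}^{\mathbb L}\ \mathbb T_i\mathbf Z(x_i)\Bigr)\overset{?}{=}\partial W_T\bigl(\Phi_{f_1\mathbf 1_1\otimes\cdots\otimes f_n\mathbf 1_1}\bigr).\tag{H}$$
He proved (H) when $n=2$ and $x_1,x_2$ both have unit norm. To my knowledge this is the only case known beyond (KR).

### 1.3 New results

By Howe's unramified duality theorem ([Howe, Thm. 7.1], [MVW, Ch. 5]), for each spherical Hecke function $f$ on $U(V)$ and each $r$ there is an element $h$ of the spherical Hecke algebra of $(G_r,K_r)$ with $h\mathbf 1_r=f\mathbf 1_r$. We say that $h$ *matches* $f$.

Let $n=r_1+\dots+r_\ell$. Split a basis of $\mathbb V$ into blocks $x=(x^1,\dots,x^\ell)$ of these sizes, and put $T=(x,x)$. Embed $\prod_i G_{r_i}$ in $G_n$ accordingly. For Hecke operators $\mathbb T_1,\dots,\mathbb T_\ell$ with functions $f_1,\dots,f_\ell$, put
$$\mathrm{Int}(\mathbb T_\bullet;x)=\chi\bigl(\mathcal N,\ \mathbb T_1\mathbf Z(x^1)\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathbb T_\ell\mathbf Z(x^\ell)\bigr).$$

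**Theorem A.** *This number is finite. For any $h_i$ on $G_{r_i}$ matching $f_i$,*
$$\mathrm{Int}(\mathbb T_\bullet;x)=\partial W_T\bigl((h_1\otimes\cdots\otimes h_\ell)\Phi^\circ\bigr),$$
*where the $h_i$ act on every $I(s)$ by right translation. In particular, the intersection number depends on the $\mathbb T_i$ only through the $f_i$.*

**Theorem B.** *If some $r_i\ge n/2$, then also*
$$\mathrm{Int}(\mathbb T_\bullet;x)=\partial W_T\bigl(\Phi_{f_1\mathbf 1_{r_1}\otimes\cdots\otimes f_\ell\mathbf 1_{r_\ell}}\bigr).$$
*In particular, (H) holds for every basis if $n=2$. For every $n$, it holds whenever at most $n/2$ of the $\mathbb T_i$ differ from the identity.*

**Theorem C.** *Let $n\ge3$ and $r=\lfloor n/2\rfloor+1$. Take $\mathbb T_1=\dots=\mathbb T_r=\mathbb T^{(2)}$, and let the other $\mathbb T_i$ be the identity. There is a basis for which the left and right sides of (H) are*

- *$1$ and $0$, if $n$ is odd;*
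- *$q+2$ and $1$, if $n$ is even.*

Thus the bound in Theorem B is sharp for every $n\ge 3$, and Theorem A is the corrected form of the conjecture. The case $\mathbb T_i=1$ of Theorem A is (KR), which we use as an input.

The proof first shows that special cycles of codimension at most $n/2$ are flat (§2). Together with an intersection-theoretic lemma (§3), this lets us compute Hecke operators on the generic fibre (§4). The idea of transporting identities from the generic fibre by flatness in low codimension appears in [HM] for orthogonal Shimura varieties. In §5 we show when the derivative is independent of the choice of section.

## 2. Flatness in codimension at most $n/2$

We use the following facts from [VW] and [LZ, §2]. For a lattice $L\subset\mathbb V$ of rank $n$, the cycle $\mathcal Z(L)$ is a proper scheme over $\breve O$ on which $\varpi$ is nilpotent. Its reduced subscheme is a finite union of projective Deligne–Lusztig varieties $\mathcal V(\Lambda)$, indexed by the vertex lattices $\Lambda\supset L$. Each has dimension at most $w$.

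Let $R\cong\breve O[[t_1,\dots,t_{n-1}]]$ be the completed local ring of $\mathcal N$ at a closed point. Over a quotient of $R$, $p$-divisible groups and their homomorphisms are the same on $\mathrm{Spf}$ and on $\mathrm{Spec}$ [dJ, §2.4]. The maximal ideals of $R[1/\varpi]$ are the classical points of the generic fibre that specialize to the given closed point, and the completed local rings agree [dJ, §7.1].

Let $D$ be the rank $n$ eigenspace for $O_F$ in the covariant de Rham realization of $X$ whose Hodge sequence is
$$0\to D^1\to D\to\omega^{-1}\to0,$$
with $\omega^{-1}\subset\mathrm{Lie}\,X$ a line bundle. A homomorphism $y:\bar E\to X$ gives a section $y_{\rm dR}$ of $D^1$. By Grothendieck–Messing theory, $y_{\rm dR}$ extends canonically to a section of $D$ on any square-zero thickening, and $y$ lifts exactly when this extension lies in $D^1$. This has two standard consequences (compare [H1]).

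First, on the first infinitesimal neighbourhood of $\mathcal Z(y)$, the divisor $\mathcal Z(y)$ is the zero scheme of a section of $\omega^{-1}$. Hence
$$\text{the conormal bundle of }\mathcal Z(y)\text{ is }\omega|_{\mathcal Z(y)}.\tag{2}$$

Second, let $g\in R$ be an equation of $\mathcal Z(y)$ and let $\delta$ be a continuous $\breve O$-derivation of $R$, with Kodaira–Spencer image $\kappa_\delta\in\mathrm{Hom}(D^1,\omega^{-1})$. Applying the criterion to the deformation $a\mapsto a+\varepsilon\delta(a)$ shows that $\delta(g)$ and $\kappa_\delta(y_{\rm dR})$ generate the same ideal of $R/(g)$. The map $\delta\mapsto\kappa_\delta$ is an isomorphism, so we obtain a Jacobian criterion.

**(J)** *Let $\mathfrak p\subset R$ be a prime containing equations $g_i$ of $\mathcal Z(y_i)$, $1\le i\le r$. Suppose the $y_{i,\rm dR}$ are independent in $D\otimes\kappa(\mathfrak p)$. Then the $dg_i$ are independent at $\mathfrak p$. Hence the $g_i$ are part of a regular system of parameters of $R_{\mathfrak p}$, and of $R_{\mathfrak p}/\varpi$ if $\varpi\in\mathfrak p$.*

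**Lemma 2.1.** *Let $\kappa$ be an algebraically closed field over $R/\varpi$ such that $X_\kappa$ is not supersingular. Put $H=\mathrm{Hom}_{O_F}(\bar E_\kappa,X_\kappa)$. Then $H\otimes_{O_F}\kappa\to D\otimes\kappa$ is injective.*

*Proof.* Let $M=M_0\oplus M_1$ be the covariant relative Dieudonné module, with Verschiebung $\mathsf V$ and $D\otimes\kappa=M_0/\varpi M_0$. Put $\tau=\varpi\mathsf V^{-2}$ and $B=\mathsf VM_1$. Then $H=B^{\tau=1}$. By the signature condition, both $B$ and $\tau B$ have colength one in $M_0$. In particular, the slopes of $\tau$ sum to zero.

Write $M_0[1/\varpi]=N^0\oplus N'$, where $N^0$ is the slope zero part, and let $\mathrm{pr}$ be the projection to $N'$. Since $X_\kappa$ is not supersingular, $N'\neq0$. So $N'$ has both positive and negative slopes.

If $\mathrm{pr}\,B=\mathrm{pr}\,M_0$, then $\tau$ preserves this lattice, which the negative slope forbids. Thus $\mathrm{pr}\,B$ has colength one in $\mathrm{pr}\,M_0$, and therefore $B\cap N^0=M_0\cap N^0$. The same argument with $\tau^{-1}$ gives $\tau B\cap N^0=M_0\cap N^0$.

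Hence $\tau$ maps $B\cap N^0$ onto itself, so an $O_F$-basis of $H$ is a basis of $B\cap N^0$. This module equals $M_0\cap N^0$, a direct summand of $M_0$. ∎

**Proposition 2.2.** *Let $x$ be a linearly independent $r$-tuple, with $r\le n/2$. Then $\mathcal Z(x)$ is empty or a local complete intersection of codimension $r$, flat over $\breve O$. At every classical point of its generic fibre, its $r$ equations are part of a regular system of parameters.*

*Proof.* At a classical point with residue field $E$, the framing identifies $D\otimes E$ with $\mathbb V\otimes_FE$, and $x_{i,\rm dR}$ with $x_i\otimes1$. So (J) gives the last assertion.

For the rest it suffices to show that the equations together with $\varpi$ form a regular sequence in $R$. Let $\mathfrak p$ be a prime containing all of them, and put $A=R/\mathfrak p$. We must show that $\dim A\le n-r-1$.

Suppose first that $X$ is supersingular at $\mathfrak p$. Then it is supersingular at every point of the normalization $\tilde A$ of $A$. An isoclinic $p$-divisible group over a complete normal noetherian local domain of characteristic $p$ with algebraically closed residue field is isogenous to a constant one [OZ, §§2–3]. By rigidity, the framing is therefore a quasi-isogeny over $\mathrm{Spec}\,\tilde A$. It follows that some lattice $L\subset\mathbb V$ of rank $n$ lifts over $\tilde A$. So $\mathfrak p$ contains the ideal of $\mathcal Z(L)$, and
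$$\dim A\le w\le n-r-1.$$

Now suppose that $X$ is not supersingular at $\mathfrak p$. Every vector in the $F$-span of $x$ gives a quasi-homomorphism over $\mathrm{Spec}\,A$. Let $L'$ consist of those that are homomorphisms over $\overline{\kappa(\mathfrak p)}$. It is a saturated rank $r$ submodule of the module $H$ of Lemma 2.1.

Being a homomorphism is a closed condition, since it says that a multiple $\varpi^Ny$ kills $\bar E[\varpi^N]$. Hence $L'$ lifts over $A$. By Lemma 2.1, criterion (J) applies to a basis of $L'$. Thus $\mathfrak p$ has height at least $r$ in $R/\varpi$, as required. ∎

## 3. Intersection theory near a special cycle

We need the codimension filtration on $K$-theory to be multiplicative. The theorem of Gillet and Soulé [GS] concerns schemes, so we prove a version for the formal schemes at hand.

Fix a lattice $L\subset\mathbb V$ of rank $n$, and let $\mathcal X$ be the completion of $\mathcal N$ along $\mathcal Z(L)$. It is a noetherian regular formal scheme of dimension $n$. Since $\mathcal Z(L)$ is a scheme, its ideal $\mathcal I$ is an ideal of definition of $\mathcal X$.

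**Lemma 3.1.** *For every coherent sheaf $\mathcal E$ on $\mathcal X$, the sheaf $\mathcal E\otimes\omega^a$ is globally generated for all large $a$.*

*Proof.* We first show that $\omega$ is ample on $\mathcal Z(L)$. It suffices to check this on the perfection of each $\mathcal V(\Lambda)$. There the Dieudonné module $M$ lies between the constant modules $M^-$ and $M^+$ of $\Lambda\otimes\bar E$ and $\Lambda^\vee\otimes\bar E$.

The subbundle $\mathcal U=M_0/M_0^-$ of $M_0^+/M_0^-$ gives the embedding of the Deligne–Lusztig variety in a Grassmannian [VW, §4]. So $\det\mathcal U$ is anti-ample. The polarization identifies $M_1/M_1^-$ with the annihilator of $\mathcal U$, whose determinant is again $\det\mathcal U$. Since $\mathsf VM_1^-=M_0^-$ and $\mathsf V$ is inverse-Frobenius linear, the subbundle $\mathsf VM_1/M_0^-$ of $\mathcal U$ has determinant $(\det\mathcal U)^{1/q}$. Therefore
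$$\omega^{-1}=M_0/\mathsf VM_1\cong(\det\mathcal U)^{1-1/q},$$
and $\omega$ is ample.

By (2), $\mathcal I/\mathcal I^2$ is a quotient of $\omega^{\oplus n}$. Hence
$$\bigoplus_{j\ge0}(\mathcal I^j\mathcal E/\mathcal I^{j+1}\mathcal E)\otimes\omega^{-j}$$
is a coherent sheaf on $\mathcal Z(L)\times\mathbb A^n$. Serre vanishing on this scheme gives an $a_0$ such that
$$H^1\bigl((\mathcal I^j\mathcal E/\mathcal I^{j+1}\mathcal E)\otimes\omega^a\bigr)=0\qquad\text{for all }j\ge0,\ a\ge a_0 .$$
So all sections of $(\mathcal E/\mathcal I\mathcal E)\otimes\omega^a$ lift to $\mathcal E\otimes\omega^a$. For large $a$ they generate it, by Nakayama's lemma. ∎

A complex is *supported on* a closed formal subscheme $Z$ if its cohomology is locally killed by a power of the ideal of $Z$. For $Z\subset\mathcal X$, let $\mathsf K^Z$ be the Grothendieck group of coherent sheaves supported on $Z$, tensored with $\mathbb C$. By Lemma 3.1 and regularity, it is also the complexified Grothendieck group of bounded complexes of vector bundles supported on $Z$.

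Let $\mathsf F^c\mathsf K^Z$ be spanned by the sheaves whose support has codimension at least $c$ in the spectrum of every completed local ring $R$. Thus $\mathsf F^{n+1}=0$.

**Lemma 3.2.**

1. *Consider a linear combination of sheaves supported on $Z$, each in codimension at least $c$. If its total length at every height $c$ prime of every $R$ is zero, then it lies in $\mathsf F^{c+1}\mathsf K^Z$.*
2. *$\mathsf F^a\mathsf K^Z\cdot\mathsf F^b\mathsf K^{Z'}\subset\mathsf F^{a+b}\mathsf K^{Z\cap Z'}$.*

*Proof.* (1) The conditions on the coefficients are linear equations over $\mathbb Z$. So it suffices to treat a difference $[\mathcal E]-[\mathcal E']$. The affine coordinate rings of $\mathcal X$ are excellent [Va], so radicals of coherent ideals are coherent. After passing to associated graded sheaves, we may assume that $\mathcal E$ and $\mathcal E'$ are modules on a reduced closed formal subscheme of codimension at least $c$.

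The coordinate rings of a finite affine cover have only finitely many height $c$ primes $\eta$ on this subscheme. At each of them, $\mathcal E_\eta$ and $\mathcal E'_\eta$ are $\kappa(\eta)$-vector spaces of equal dimension.

For large $a$, choose global generators $s_1,\dots,s_N$ of $\mathcal Hom(\mathcal E,\mathcal E')\otimes\omega^a$. At each $\eta$, the determinant of $\sum u_is_i$ is a nonzero polynomial in the $u_i$. The Teichmüller representatives form an infinite subset of $\breve O$ that injects into every $\kappa(\eta)$. So we can choose the $u_i$ among them with all these determinants nonzero.

The resulting map $\mathcal E\to\mathcal E'\otimes\omega^a$ has kernel and cokernel of codimension greater than $c$. Hence $[\mathcal E]\equiv[\mathcal E'\otimes\omega^a]$ modulo $\mathsf F^{c+1}$. The same argument applied to the pair $(\mathcal E',\mathcal E')$ gives $[\mathcal E']\equiv[\mathcal E'\otimes\omega^a]$.

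(2) We follow [GS], using the second Adams operation in the form given in [BMTW]. Let $C$ be a bounded complex of vector bundles. Since $2$ is invertible, the involution exchanging the factors splits $C\otimes C$ into two eigencomplexes. Put
$$\theta(C)=[(C\otimes C)^+]-[(C\otimes C)^-].$$
This vanishes on acyclic complexes. It is additive in short exact sequences, because the involution exchanges the two cross terms. It also preserves supports, is multiplicative, and commutes with localization and completion.

On the Koszul complex of one element, $\theta$ is multiplication by $2$. Over a regular local ring of dimension $c$, the Grothendieck group with support in the closed point is generated by a Koszul complex on $c$ elements. So there $\theta=2^c$.

By (1), $\theta-2^c$ therefore maps $\mathsf F^c$ into $\mathsf F^{c+1}$. It follows that $\theta$ is diagonalizable and that $\mathsf F^c$ is the sum of its eigenspaces with eigenvalues $2^c,\dots,2^n$. Multiplicativity of $\theta$ proves (2). ∎

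## 4. Hecke operators on special cycles

Let $x$ be a linearly independent $r$-tuple with $0\le r\le n/2$. In this section, $z$ denotes a point of a generic fibre with values in an algebraic closure of $\breve O[1/\varpi]$.

For such a point of $\mathcal N$, the module $\Xi_z=\mathrm{Hom}_{O_F}(T_p\bar E,T_pX_z)$ is a self-dual hermitian lattice, hence isometric to $\Xi$. (Tate modules are used similarly in [LZ, §4].) If $z\in\mathcal Z(\varpi^Nx)$ for some $N$, then $x$ gives a tuple $x_z$ in $\Xi_z\otimes F$ with Gram matrix $(x,x)$. A homomorphism over the valuation ring is divisible by $\varpi$ exactly when it is so on Tate modules. Hence, for $a\in GL_r(F)$,
$$z\in\mathcal Z(xa)\iff x_za\in\Xi_z^r.\tag{3}$$
For $\varphi\in S(V^r)^K$ the value $\varphi(x_z)$ is well defined. We set it equal to $0$ if $z$ lies in no $\mathcal Z(\varpi^Nx)$.

Let $C$ be a bounded coherent complex on $\mathcal N$, $\mathcal N^{[t]}$ or $\mathcal N^{[0,t]}$, whose support in the generic fibre has codimension at least $r$. Put
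$$m_C(z)=\sum_i(-1)^i\,e_{n-1-r}\bigl(H^i(C)_z\bigr),$$
where $e_d$ is the Hilbert–Samuel multiplicity in dimension $d$ over the local ring of the generic fibre. Extend $m_C$ linearly to formal combinations of complexes.

**Definition.** A linear combination $C$ of complexes on $\mathcal N$ *has type* $(x,\varphi)$ if its terms are supported on some $\mathcal Z(\varpi^Nx)$ and $m_C(z)=\varphi(x_z)$ for all $z$.

This condition involves only the values of $\varphi$ on tuples with Gram matrix $(x,x)$.

**Proposition 4.1.**

1. *$\mathbf Z(xa)$ has type $(x,\ v\mapsto\mathbf 1_r(va))$.*
2. *Suppose $C$ and $C'$ have types $(x,\varphi)$ and $(x',\varphi')$. If the concatenation $x''$ of $x$ and $x'$ is independent of length at most $n/2$, then $C\otimes^{\mathbb L}C'$ has type $(x'',\varphi\otimes\varphi')$.*
3. *If $C$ has type $(x,\varphi)$ and $\mathbb T$ has function $f$, then $\mathbb TC$ has type $(x,f\varphi)$.*

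*Proof.* Part (1) follows from (3) and Proposition 2.2.

For (2), it suffices to consider a point $z$ of $\mathcal Z(\varpi^Nx'')$, with $N$ large. Let $S$ be its local ring, and let $J,J'$ be the ideals of $\mathcal Z(\varpi^Nx)$ and $\mathcal Z(\varpi^Nx')$. The ring $S/J$ is regular local, so the Grothendieck group of modules supported on $V(J)$ is $\mathbb Z\cdot[S/J]$. Thus $[C_z]=m_C(z)[S/J]$, and likewise for $C'$. By Proposition 2.2, $S/J\otimes^{\mathbb L}S/J'=S/(J+J')$, and this ring is regular. So the multiplicities multiply.

For (3) we may take $\mathbb T=\mathbb T^{(t)}$. In a diagram $X\leftarrow Y\to X'$ from the correspondence, both kernels are killed by $\varpi$. So if $y$ lifts to $X$, then $\varpi y$ lifts to $Y$ and to $X'$. For tuples $x$ of any length, it follows that
$$C\text{ is supported on }\mathcal Z(\varpi^Nx)\ \Longrightarrow\ \mathbb T^{(t)}C\text{ is supported on }\mathcal Z(\varpi^{N+1}x).\tag{4}$$

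Passage to the generic fibre commutes with pullback and with proper direct image. Each $\pi=\pi_i$ is finite étale there. Therefore
$$m_{L\pi^*C}(z)=m_C(\pi z),\qquad m_{R\pi_*C}(z)=\sum_{\pi z'=z}m_C(z').$$

By taking schematic closures of finite subgroups, the fibre of $\pi_1$ over $z$ is identified with the set of vertex lattices $\Lambda\subset\Xi_z$ of type $t$. The fibre of $\pi_2$ through such a point is the set of self-dual lattices containing $\Lambda$. The isogenies respect the framings, so they identify the tuples $x_z$. Choosing an isometry $\Xi_z\cong\Xi$, we obtain
$$m_{\mathbb T^{(t)}C}(z)=\sum_{\Lambda\subset\Xi}\ \sum_{\substack{g\in U(V)/K\\ g\Xi\supset\Lambda}}\varphi(g^{-1}x_z)=(f^{(t)}\varphi)(x_z).\qquad∎$$

By (4), the product defining $\mathrm{Int}(\mathbb T_\bullet;x)$ is supported on some proper scheme $\mathcal Z(L)$. This proves the finiteness in Theorem A.

**Corollary 4.2.** *Let $(x^1,\dots,x^\ell)$ be a basis of $\mathbb V$. For each $i$, suppose that either $C_i=C_i'=\mathbf Z(x^i)$, or $r_i\le n/2$ and $C_i,C_i'$ have the same type $(x^i,\varphi_i)$. Then*
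$$\chi(C_1\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}C_\ell)=\chi(C_1'\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}C_\ell').$$

*Proof.* Choose $N$ such that $C_i$ and $C_i'$ are supported on $Z_i=\mathcal Z(\varpi^Nx^i)$ for every $i$. Both Euler characteristics can be computed on the completion $\mathcal X$ of $\mathcal N$ along $\bigcap_iZ_i$. The classes of $C_i$ and $C_i'$ lie in $\mathsf F^{r_i}\mathsf K^{Z_i}$, by Lemma 3.2(2) in the first case and by Proposition 2.2 in the second.

In the second case, let $\mathfrak p\subset R$ be a height $r_i$ prime on $Z_i$. By flatness, $\varpi\notin\mathfrak p$. So $\mathfrak p$ specializes to a classical point $z$ of the generic fibre, where $Z_i$ is regular. The total length of $C_i-C_i'$ at $\mathfrak p$ is therefore $m_{C_i}(z)-m_{C'_i}(z)=0$.

By Lemma 3.2(1), $C_i-C_i'\in\mathsf F^{r_i+1}$. By Lemma 3.2(2), the two products differ by an element of $\mathsf F^{n+1}=0$. ∎

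## 5. Independence of the section

The next lemma is in the spirit of the uncertainty principle of [LZ].

**Lemma 5.1.** *If $m\ge n/2$, then $S(\mathbb V^m)^{K_m}=0$.*

*Proof.* The hypothesis says that $m>w$. Let $U\subset\mathbb V$ be a maximal totally isotropic subspace.

*Step 1: every $\xi\in S(\mathbb V)^{K_1}$ satisfies $\int_U\xi=0$.* The function $\xi$ is supported on vectors of integral norm and is a scalar multiple of its Fourier transform. Define
$$\xi_U(u)=\int_U\xi(u+v)\,dv,\qquad u\in U^\perp/U .$$
By Fourier inversion, the Fourier transform of $\xi_U$ is a constant multiple of $(\hat\xi)_U$. So $\xi_U$ has the same two properties.

The space $U^\perp/U$ has Gram matrix $(\varpi)$ or $\mathrm{diag}(1,\varpi)$. Its vectors of integral norm form a lattice $\Lambda_0$ with $\Lambda_0\subsetneq\Lambda_0^\vee$. Thus $\xi_U$ is supported on $\Lambda_0$ and invariant under translation by $\Lambda_0^\vee$. This forces $\xi_U=0$.

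*Step 2: every $\varphi\in S(\mathbb V^m)^{K_m}$ vanishes on $U^m$.* For a full lattice $M\subset U$, the group $GL_m(O_F)$ is transitive on the $m$-tuples that generate $M$. So $\varphi$ takes a single value $\gamma(M)$ on them.

Suppose some $\gamma(M)\ne0$. Since $\varphi$ has compact support, we may take $M$ maximal with this property. As $m-1\ge w$, we can choose generators $v_1,\dots,v_{m-1}$ of $M$. Applying Step 1 in the last variable gives
$$0=\int_U\varphi(v_1,\dots,v_{m-1},v)\,dv=\int_U\gamma(M+O_Fv)\,dv=\mathrm{vol}(M)\,\gamma(M),$$
a contradiction. Tuples spanning $U$ are dense in $U^m$, so Step 2 follows.

*Step 3.* Since $U$ was arbitrary, $\varphi$ vanishes on all tuples with zero Gram matrix. By compactness, there is $c>0$ such that no Gram matrix on the support of $\varphi$ is divisible by $\varpi^{2c}$.

Let $\mathcal J\subset K_m$ be the standard Iwahori subgroup, and let $d=\mathrm{diag}(\varpi^c1_m,\varpi^{-c}1_m)\in G_m$. The double coset $\mathcal Jd\mathcal J$ is the disjoint union of the cosets $n(b)d\mathcal J$, for $b\in\mathrm{Herm}_m(O_F)/\varpi^{2c}$. By (1), its Hecke operator sends $\varphi$ to a constant multiple of
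$$v\longmapsto \mathbf 1_{\mathrm{Herm}_m(O_F)}\bigl((v,v)\bigr)\,\varphi(\varpi^cv),$$
which is zero. Every double coset is invertible in the Iwahori–Hecke algebra, by the Iwahori–Matsumoto relations. Hence $\varphi=0$. ∎

**Proposition 5.2.** *Let $T$ be the Gram matrix of a basis of $\mathbb V$. Let $m\ge n/2$, and embed $K_m$ in $G_n$ using any $m$ of the coordinates. If two $K_m$-invariant holomorphic sections $\Phi,\Psi$ agree at $s=0$, then $\partial W_T(\Phi)=\partial W_T(\Psi)$.*

*Proof.* Write $\Phi-\Psi=s\Theta$, with $\Theta$ holomorphic and $K_m$-invariant. The derivatives of the two Whittaker functions differ by $W_T(0,\Theta)$.

By Kudla and Sweet [KS, Thm. 1.2], $I(0)$ is the direct sum of the images of $S(V^n)$ and $S(\mathbb V^n)$ under the equivariant maps $\varphi\mapsto(g\mapsto(g\varphi)(0))$. Lemma 5.1 gives
$$S(\mathbb V^n)^{K_m}=S(\mathbb V^m)^{K_m}\otimes S(\mathbb V^{n-m})=0 .$$
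Averaging over $K_m$ shows that $\Theta_0$ comes from $S(V^n)$. Since $V$ does not represent $T$, the functional $W_T(0,\cdot)$ vanishes on that image. ∎

## 6. Proofs of Theorems A and B

For a finite sum $h=\sum_jc_j\,n(b_j)m(a_j)\in\mathbb C[P_r]$ and an independent $r$-tuple $x$, define
$$\mathbf Z_h(x)=\sum_jc_j\,\mu(a_j)\,|\det a_j|_F^{n/2}\,\psi(\mathrm{tr}\,b_j(x,x))\ \mathbf Z(xa_j).$$
This construction takes tensor products of the elements $h$ to derived tensor products. If $r\le n/2$, then $\mathbf Z_h(x)$ has type $(x,h\mathbf 1_r)$, by (1) and Proposition 4.1(1).

Now let $x$ be a basis and $T=(x,x)$. A change of variables gives
$$W_T(s,n(b)m(a)\Phi^\circ)=\mu(a)\,|\det a|_F^{n/2-s}\,\psi(\mathrm{tr}\,bT)\,W_{a^*Ta}(s,\Phi^\circ).$$
The last factor vanishes at $s=0$. Differentiating and applying (KR) to the bases $xa$, we find
$$\chi(\mathbf Z_h(x))=\partial W_T(h\Phi^\circ)\qquad\text{for all }h\in\mathbb C[P_n].\tag{5}$$

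By the Iwasawa decomposition, a spherical Hecke function on $G_r$ acts on $K_r$-fixed vectors as an element of $\mathbb C[P_r]$. We use the same letter for both.

**Proof of Theorem A when all $r_i\le n/2$.** By Proposition 4.1, both $\mathbb T_i\mathbf Z(x^i)$ and $\mathbf Z_{h_i}(x^i)$ have type $(x^i,f_i\mathbf 1_{r_i})$. Corollary 4.2 gives
$$\mathrm{Int}(\mathbb T_\bullet;x)=\chi(\mathbf Z_{h_1\otimes\cdots\otimes h_\ell}(x)),$$
and (5) finishes this case.

**Proof of Theorem A when one block is larger.** Say $r_1>n/2$. Put
$$r'=n-r_1,\quad x'=(x^2,\dots,x^\ell),\quad h'=h_2\otimes\cdots\otimes h_\ell,\quad \varphi'=h'\mathbf 1_{r'}.$$
Let $C$ be the derived tensor product of the $\mathbb T_i\mathbf Z(x^i)$ for $i\ge2$, with $C=\mathcal O_{\mathcal N}$ if $\ell=1$. It has type $(x',\varphi')$ by Proposition 4.1.

The projection formula gives
$$R\Gamma(\mathcal N,\mathbb T^{(t)}A\otimes^{\mathbb L}B)\cong R\Gamma\bigl(\mathcal N^{[t]},\,R\pi_{2*}L\pi_1^*A\otimes^{\mathbb L}R\pi_{2*}L\pi_1^*B\bigr),$$
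which is symmetric in $A$ and $B$. Hence
$$\mathrm{Int}(\mathbb T_\bullet;x)=\chi(\mathbf Z(x^1)\otimes^{\mathbb L}\mathbb T_1^\dagger C),$$
where $\mathbb T_1^\dagger$ is obtained by reversing all words. Its function is still $f_1$, so $\mathbb T_1^\dagger C$ has type $(x',f_1\varphi')$.

The actions of $U(V)$ and $G_{r'}$ commute. By Howe's theorem, we can therefore write
$$f_1\varphi'=h'f_1\mathbf 1_{r'}=h''\mathbf 1_{r'}\qquad\text{with }h''\in\mathbb C[P_{r'}].$$
Corollary 4.2 and (5) give
$$\mathrm{Int}(\mathbb T_\bullet;x)=\partial W_T((1\otimes h'')\Phi^\circ).$$

The sections $(1\otimes h'')\Phi^\circ$ and $(h_1\otimes h')\Phi^\circ$ are both $K_{r_1}$-invariant. At $s=0$ they are the images of $\mathbf 1_{r_1}\otimes f_1\varphi'$ and $f_1\mathbf 1_{r_1}\otimes\varphi'$. These images agree, because $S(V^n)\to I(0)$ is $U(V)$-invariant and $f_1(g)=f_1(g^{-1})$. Proposition 5.2 completes the proof. ∎

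**Proof of Theorem B.** The sections $(h_1\otimes\cdots\otimes h_\ell)\Phi^\circ$ and $\Phi_{f_1\mathbf 1_{r_1}\otimes\cdots\otimes f_\ell\mathbf 1_{r_\ell}}$ agree at $s=0$ and are invariant under every $K_{r_i}$. If some $r_i\ge n/2$, Theorem A and Proposition 5.2 give the formula.

For $n=2$, a block of size one already satisfies $r_i\ge n/2$. If at most $n/2$ of the operators in (H) are nontrivial, combine the remaining divisors into a single block, which has size at least $n/2$. ∎

## 7. Proof of Theorem C

### 7.1 The Schwartz function

Put $\phi=f^{(2)}\mathbf 1_1$. Then $\phi(v)$ counts the pairs $(\Lambda,\Xi')$ with $\Xi'$ self-dual, $v\in\Xi'$, and $\Lambda\subset\Xi\cap\Xi'$ a vertex lattice of type $2$. So $\phi$ is supported on the vectors of integral norm in $\varpi^{-1}\Xi$.

If such a vector $v$ is not in $\Xi$, there is exactly one pair, namely $\Lambda=(\Xi+O_Fv)^\vee$ and $\Xi'=\Lambda+O_Fv$. Thus $\phi(v)=1$.

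If $v\in\Xi$, each $\Lambda$ contributes $q+1$ when $v\in\Lambda$ and $1$ otherwise. So $\phi(v)$ depends only on $v$ modulo $\varpi\Xi$. By Witt's theorem, it depends only on the norm of $v$ and on whether $v\in\varpi\Xi$.

Consequently, for nonzero $y\in\mathbb V$ of integral norm, there are integers $\alpha,\beta$ such that
$$\mathbb T^{(2)}\mathbf Z(y)\quad\text{and}\quad\mathbf Z(\varpi y)+\alpha\mathbf Z(y)+\beta\mathbf Z(\varpi^{-1}y)\quad\text{have the same type.}\tag{6}$$

### 7.2 The basis

Since $n\ge3$, we have $w\ge1$. Choose mutually orthogonal hyperbolic pairs $e_i,e_i'$ in $\mathbb V$, for $1\le i\le w$, with $(e_i,e_i')=1$. If $n$ is odd, their orthogonal complement has a basis $u$ with $(u,u)=\varpi$. If $n$ is even, it has an orthogonal basis $u,u'$ with norms $\varpi,\varpi^2$. Put
$$y_i=e_i\ \ (i\le w),\qquad y_{w+1}=e_1+u-\tfrac{\varpi}{2}e_1',\qquad y_{w+2}=e_1+u'\ \ (n\text{ even}).$$
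In both cases this gives $r=\lfloor n/2\rfloor+1=n-w$ vectors. Take
$$x=(\varpi^{-1}y_1,\dots,\varpi^{-1}y_r,\ e_1',\dots,e_w'),\qquad L=\langle y_1,\dots,y_r,e_1',\dots,e_w'\rangle .$$
For example, when $n=3$,
$$T=(x,x)=\varpi^{-1}\begin{pmatrix}0&-\frac12&1\\-\frac12&0&1\\1&1&0\end{pmatrix}.$$

The construction has three properties.

**(a)** For $i\le r$, the vector $x_i$ has integral norm, and $(x_i,x_j)=\varpi^{-1}$ for some $j>r$.

**(b)** The $y_i$ span a totally isotropic subspace of $L/\varpi L$ of dimension $r>n/2$.

**(c)** The lattice $L$ is the orthogonal sum of a self-dual lattice and $\langle u\rangle$ or $\langle u,u'\rangle$. If $n$ is odd, its only integral overlattice is $L$. If $n$ is even, its integral overlattices are $L$ and $L^+=L+O_F\varpi^{-1}u'$.

Substitute (6) into the left side of (H), using Corollary 4.2. By (a), every term containing $\mathbf Z(x_i)$ or $\mathbf Z(\varpi^{-1}x_i)$ with $i\le r$ has empty support. So the left side of (H) equals
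$$\chi\bigl(\mathbf Z(y_1,\dots,y_r,e'_1,\dots,e'_w)\bigr).\tag{7}$$

### 7.3 Counting representations

For an integer $s\ge0$, let $H_s$ be a self-dual lattice of rank $2s$. Put $\Xi_s=\Xi\oplus H_s$, $N=n+2s$ and $\mathsf X=q^{-2s}$. For $\varphi\in S(V^n)$, the function $W_T(s,\Phi_\varphi)$ is a polynomial in $\mathsf X$, with values
$$W_T(s,\Phi_\varphi)=\lim_{e\to\infty}q^{en^2}\int_{(v,v)\equiv T\bmod\varpi^e}(\varphi\otimes\mathbf 1_{H_s^n})(v)\,dv.\tag{8}$$
Here $v\in(\Xi_s\otimes F)^n$ and $\mathrm{vol}(\Xi_s^n)=1$. See [KR2, §10] and [H2, §2].

We evaluate such densities by decomposing into primitive representations, as in [CY] and [LZ, §3]. Put
$$Q_d(\mathsf X)=\prod_{i=0}^{d-1}\bigl(1-(-q)^{i-n}\mathsf X\bigr).$$
Then $Q_n(1)=c(n)$, $Q_{n+1}=(1-\mathsf X)Q_n$, and $Q_{n+2}=(1+q\mathsf X)Q_{n+1}$.

Consider a hermitian $\mathbb F_{q^2}$-space of dimension $j$ whose radical has dimension $\rho$. Choosing the images of basis vectors one at a time shows that its number of injective isometries into $\Xi_s/\varpi\Xi_s$ is
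$$q^{j(2N-j)}\,Q_{j+\rho}(\mathsf X).\tag{9}$$

Every representation $L\to\Xi_s$ extends to a primitive representation of a unique integral overlattice $L'$. Changing basis from $L$ to $L'$ multiplies the density by $\mathsf X^{2\,\mathrm{length}(L'/L)}$. By Hensel's lemma, the primitive density is $q^{-n(2N-n)}$ times the number of injective isometries modulo $\varpi$.

Hence the density of $L$ is $Q_{n+1}$ for odd $n$, and $Q_{n+2}+\mathsf X^2Q_{n+1}$ for even $n$. By (KR) and (7), **the left side of (H) is $1$ for odd $n$ and $q+2$ for even $n$.**

For the right side, apply (8) to $\varphi=\phi^{\otimes r}\otimes\mathbf 1_{w}$, with $e$ large. On the support of the integrand, $v_j\in\Xi_s$ for $j>r$. By (a), this forces $v_i\notin\Xi_s$ for $i\le r$. The $V$-component of each such $v_i$ has integral norm, because $v_i$ and its $H_s$-component do. By §7.1, we may therefore replace $\phi$ in (8) by the characteristic function of $\varpi^{-1}\Xi$.

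Now multiply $v_1,\dots,v_r$ by $\varpi$. The Jacobian factor is $q^{2r(N-n)}=\mathsf X^{-2r}$. Thus $W_T(s,\Phi_\varphi)$ is $\mathsf X^{-2r}$ times the density of those representations $L\to\Xi_s$ that send $y_1,\dots,y_r$ into $\Xi\oplus\varpi H_s$.

For an overlattice $L'$, let $U_{L'}\subset L'/\varpi L'$ be the span of the $y_i$. For a primitive representation of $L'$, the extra condition says that $U_{L'}$ embeds into $\Xi/\varpi\Xi$.

By (b), this is impossible for $L'=L$: a nondegenerate space of dimension $n$ has no totally isotropic subspace of dimension greater than $n/2$. For odd $n$, (c) therefore gives
$$W_T(s,\Phi_\varphi)=0\quad\text{identically.}$$

For even $n$, only $L^+$ contributes. The space $U_{L^+}$ is spanned by $e_1,\dots,e_w,u$, so it is totally isotropic of dimension $n/2$. By Witt's theorem, all its embeddings in $\Xi_s/\varpi\Xi_s$ have equally many extensions to $L^+/\varpi L^+$. By (9), the proportion of its embeddings that land in $\Xi/\varpi\Xi$ is $\mathsf X^nQ_n(1)/Q_n(\mathsf X)$. Since $2r=n+2$,
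$$W_T(s,\Phi_\varphi)=\mathsf X^{-n-2}\cdot\mathsf X^2Q_{n+1}(\mathsf X)\cdot\frac{\mathsf X^nQ_n(1)}{Q_n(\mathsf X)}=c(n)\,(1-q^{-2s}).$$

So **the right side of (H) is $0$ for odd $n$ and $1$ for even $n$.** This proves Theorem C. ∎
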